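\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{quest}{Question}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\ov}{\overline}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Herman's condition is necessary]{Herman's condition is necessary for a critical point on the boundary of a Siegel disk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a holomorphic map is injective near the closure of every relatively compact Siegel disk whose rotation number fails Herman's condition. In particular, a critical point on the boundary forces that condition. This is the converse of a theorem of Herman. It needs no hypothesis on the map away from the disk, so it applies to transcendental functions and local maps as well as to polynomials and rational maps.
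\end{abstract}

\maketitle

\section{Introduction}

Let $f:U\to\widehat\C$ be holomorphic on an open subset $U$ of the Riemann sphere. A \emph{Siegel disk} of $f$ is a maximal domain $\Delta\subset U$ on which $f$ is conformally conjugate to an irrational rotation $z\mapsto e^{2\pi i\theta}z$ of the unit disk. Disks of higher period are treated by passing to an iterate. We call $\Delta$ \emph{relatively compact} if $\ov\Delta\subset U$. This is automatic for a rational map, and for a transcendental entire function it means that $\Delta$ is bounded. The most visible reason for the rotation to stop at $\partial\Delta$ is a critical point there.

\begin{quest}
Which rotation numbers are compatible with a critical point on the boundary of a Siegel disk?
\end{quest}

The expected answer comes from circle dynamics.

\begin{definition}
An irrational number $\theta$ satisfies \emph{Herman's condition}, written $\theta\in\HH$, if all analytic circle diffeomorphisms with rotation number $\theta$ are analytically linearizable.
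\end{definition}

This class contains the diophantine numbers and is strictly contained in the class of Brjuno numbers \cite{Y}. Its relevance to Siegel disks was discovered by Ghys \cite{G} and Herman.

\begin{theorem*}[Herman \cite{H}; see also {\cite[\S1]{BF}}]
If $\Delta$ is a relatively compact Siegel disk of $f$ with rotation number in $\HH$, then $f$ is injective in no neighborhood of $\partial\Delta$.
\end{theorem*}

So either $\partial\Delta$ contains a critical point, or two of its points have the same image. The first alternative has been established for $\theta\in\HH$ in the following situations:
\begin{enumerate}
\item[(a)] $\partial\Delta$ is a Jordan curve (Ghys \cite{G});
\item[(b)] $f$ is a polynomial with one finite critical value (Herman \cite{H}) or two (Ch\'eritat and Roesch \cite{CR}), the critical point being on the boundary of some disk of the cycle;
\item[(c)] $f$ is entire of finite order, with at most two singular values, both with bounded orbit, and $\Delta$ is invariant (Benini and Fagella \cite{BF}).
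\end{enumerate}

Much less has been published in the opposite direction. Shishikura and Yang \cite{SY}, and independently Cheraghi \cite{Ch}, proved that for quadratic polynomials with rotation number of sufficiently high type, a critical point on the boundary implies $\theta\in\HH$. For general polynomials and rational maps this is part of Conjecture~III in \cite{DLZ}. We prove it for every holomorphic map.

\begin{theorem}[Main theorem]\label{thm:main}
Let $\Delta$ be a relatively compact Siegel disk of a holomorphic map $f$, with rotation number $\theta\notin\HH$. Then $f$ is injective in a neighborhood of $\ov\Delta$. In particular, $\partial\Delta$ contains no critical point.
\end{theorem}

Together with the results above, this gives the following.

\begin{corollary}
Let $\Delta$ be a relatively compact Siegel disk of a holomorphic map $f$. Then $f$ is injective near $\partial\Delta$ if and only if $\theta\notin\HH$. In each of the situations {\rm(a)}, {\rm(b)}, {\rm(c)}, there is a critical point on the boundary if and only if $\theta\in\HH$.
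\end{corollary}

The proof also describes the boundary. Let $q_n$ be the denominators of the convergents of $\theta$.

\begin{theorem}\label{thm:structure}
Under the hypotheses of Theorem~\ref{thm:main}:
\begin{enumerate}
\item a subsequence of $(f^{q_n})$ tends to the identity uniformly on $\ov\Delta$;
\item $\widehat\C\setminus\partial\Delta$ has exactly two components;
\item $\partial\Delta$ contains no periodic point.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:ring}
Suppose that $f$ is conformally conjugate, on an invariant annulus, to a rotation with rotation number $\theta\notin\HH$. If a boundary component of the annulus is contained in $U$, then $f$ is injective near it.
\end{theorem}

\subsection{Remarks}

Siegel disks of general holomorphic maps are far more flexible than those of polynomials. Ch\'eritat \cite{C} constructed relatively compact ones with a Liouville rotation number and a pseudocircle as boundary. No finiteness of the degree or of the singular set is available for such maps. Theorem~\ref{thm:main} says that one critical point on the boundary is nevertheless enough to impose Herman's condition, and hence Brjuno's.

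The same examples show that part (2) of Theorem~\ref{thm:structure} cannot be improved to a Jordan curve. That part does answer, for $\theta\notin\HH$, the question raised in \cite[\S1.2]{CR} whether the boundary of a relatively compact Siegel disk can have more than two complementary components. We prove nothing new about the case $\theta\in\HH$.

\subsection{Earlier work and the method}

The proofs in \cite{SY,Ch} rest on Inou--Shishikura renormalization. Dudko, Luo and Zhang \cite{DLZ}, extending the bounds of Dudko and Lyubich \cite{DL} and using a reduction of Buff, Ch\'eritat and Roesch \cite{BCR}, have shown that the Brjuno condition is necessary for a polynomial to have a Siegel disk. All these arguments use the global structure of the map. The model for a purely local statement is the theorem of Graczyk and \'Swi\c{a}tek \cite{GS}, by which a relatively compact Siegel disk of bounded type has a critical point on its boundary.

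We use no renormalization operator. When $q_{n+1}/q_n$ is large, $f^{q_n}$ moves points near the center much less than $f^{q_{n-1}}$ does. We follow the invariant curves outward until this stops being true, as must happen if $\partial\Delta$ contains a critical point. The main step is to show that, up to that moment, the dynamics extends to a domain $D_n$ on which it is conformally close to a rotation. The critical orbits are kept out of the way by a counting lemma of Benjamini and Schramm \cite{BS}. Comparing the Green functions of the domains $D_n$ then yields Herman's condition.

The recursion that we obtain is modeled on that of Yoccoz \cite{Y}, and related estimates for polynomials appear in \cite{SY,Ch,DLZ}. Almost invariant curves were used by P\'erez-Marco \cite{PM} to prove that $f^{q_n}\to\id$ on hedgehogs of univalent maps. The domains $D_n$ play a role similar to that of the pseudo-Siegel disks of \cite{DL}.

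\section{Preliminaries}

We write $D(z,r)$ for an open round disk and $\|x\|$ for the distance from $x$ to $\Z$. The letters $C,c$ and the symbol $O(\cdot)$ refer to positive absolute constants, unless a dependence is indicated. For the Koebe theorems, Beurling's estimate and the two-constants theorem, see \cite{GM}.

\subsection{Arithmetic}

Take $\theta\in(0,1)$. Let $\alpha_0=\theta$, let $\alpha_{n+1}$ be the fractional part of $1/\alpha_n$, and put $\beta_{-1}=1$ and $\beta_n=\alpha_0\cdots\alpha_n$. For $n\ge2$ we have $\beta_n=\|q_n\theta\|$ and
\[
\frac1{2q_n}<\beta_{n-1}<\frac1{q_n},\qquad
\|j\theta\|\ge\beta_{n-1}\ \text{ for }0<|j|<q_n,\qquad
\sum_{l\ge n}\beta_l\le4\beta_n .
\]
Define $B(\alpha_n)=\beta_{n-1}^{-1}\sum_{l\ge n}\beta_{l-1}\log(1/\alpha_l)$ and
\[
R_\alpha(x)=\begin{cases}
e^x&\text{if }x\le\log(1/\alpha),\\
\alpha^{-1}\big(x-\log(1/\alpha)+1\big)&\text{if }x\ge\log(1/\alpha).
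\end{cases}
\]

\begin{theorem*}[Yoccoz {\cite[\S2.5]{Y}}]
We have $\theta\in\HH$ if and only if $B(\theta)<\infty$ and for every $l\ge0$ there is $n>l$ with $R_{\alpha_{n-1}}\circ\dots\circ R_{\alpha_l}(0)\ge B(\alpha_n)$.
\end{theorem*}

\begin{lemma}\label{lem:arith}
If $\theta\notin\HH$, then $\inf\alpha_n=0$, and there is a sequence $(x_n)_{n\ge l}$ with $x_{n+1}=R_{\alpha_n}(x_n)$ such that $x_n\to\infty$ and $\xi_n:=\beta_{n-1}x_n\to0$.
\end{lemma}

\begin{proof}
Start from $x_l=0$. Since $R_\alpha(x)\ge x+1$, we have $x_n\to\infty$. If $\inf\alpha_n>0$, then $B(\alpha_n)$ is bounded and $\theta\in\HH$. This proves the first claim. Next,
\begin{equation}\label{eq:xi}
\xi_{n+1}=\xi_n-\beta_{n-1}\big(\log(1/\alpha_n)-1\big)\quad\text{if }x_n\ge\log(1/\alpha_n),
\end{equation}
and $\xi_{n+1}\le\beta_{n-1}$ otherwise.

If $B(\theta)<\infty$, choose $l$ so that $x_n<B(\alpha_n)$ for all $n>l$. Then $\xi_n$ is less than the tail of a convergent series. If $B(\theta)=\infty$, take $l=0$. As $\xi_n\ge0$, the case \eqref{eq:xi} cannot occur for all large $n$, so $\liminf\xi_n=0$. Since always $\xi_{n+1}\le\xi_n+\beta_{n-1}$, we get $\xi_n\to0$.
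\end{proof}

Inverting $R_{\alpha_n}$ shows that
\begin{equation}\label{eq:inverse}
x_n\le\alpha_nx_{n+1}+\log\min(x_{n+1},1/\alpha_n).
\end{equation}

\subsection{Green functions}

For a bounded simply connected domain $O$ with a base point $z$, let $\rad O$ be its conformal radius at $z$. Let $g_O$ be its Green function with pole $z$, normalized by $g_O(p)=\log(\rad O/|p-z|)+o(1)$ and extended by $0$ outside $O$.

\begin{lemma}\label{lem:cut}
If $O'$ is the component of $O\cap D(z,\sigma)$ containing $z$, then
\[
\log\frac{\rad O}{\rad O'}\le\frac{C}{\sigma^2}\int_{\sigma/2<|p-z|<\sigma}g_O^2 .
\]
\end{lemma}

\begin{proof}
Let $\chi$ be equal to $1$ on $D(z,\sigma/2)$ and to $0$ outside $D(z,\sigma)$, with $|\nabla\chi|\le2/\sigma$. Integration by parts gives
\[
0\le\int_{O'}|\nabla(\chi g_O-g_{O'})|^2=\int_{O'}g_O^2|\nabla\chi|^2-2\pi\log\frac{\rad O}{\rad O'} .\qedhere
\]
\end{proof}

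\begin{lemma}\label{lem:cusp}
Let $z_1,\dots,z_q$ be distinct points, with $q\ge2$. For each $i$, let $g_i$ be the Green function, with pole $z_i$, of a bounded simply connected domain $O_i$ that contains none of the other points. Then for $p\notin\{z_1,\dots,z_q\}$ and $\tau\le1$,
\[
\sum_{i:\ g_i(p)\le\tau}g_i(p)^2\le C\tau .
\]
\end{lemma}

\begin{proof}
Give $S=\C\setminus\{z_1,\dots,z_q\}$ its hyperbolic metric. By Shimizu's lemma, the cusp neighborhoods bounded by horocycles of length $1$ are embedded and disjoint. The hyperbolic metric of $O_i\setminus\{z_i\}$ dominates that of $S$, and it gives length $2\pi/t$ to the curve $\{g_i=t\}$. So $\{g_i\ge4\pi\}$ lies in the $i$-th cusp neighborhood. If $g_i(p)\ge t$ with $t\le1$, then $p$ is within distance $\log(4\pi/t)$ of that neighborhood.

Lift to the unit disk, with $p$ at the origin. We obtain disjoint horodisks of Euclidean diameter at least $ct$, one for each such $i$. Hence at most $C/t$ indices satisfy $g_i(p)\ge t$. Now sum over dyadic values of $t$.
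\end{proof}

\subsection{Counting points}

The next statement is a variant of \cite[Lemma~2.3]{BS}, and the proof follows theirs.

\begin{lemma}\label{lem:count}
For all $L,N\ge1$ there is $s$ with the following property. Suppose that $z_0,\dots,z_{q-1}\in\C$ and $\rho_0,\dots,\rho_{q-1}>0$ satisfy $|z_i-z_j|\ge\rho_j/2$ for $i\ne j$. Let $Z$ be a set of at most $Nq$ points. Then for some $j$, the set $Z\cap D(z_j,L\rho_j)$ is covered by $s$ points and one disk of radius $\rho_j/100$.
\end{lemma}

\begin{proof}
By the one-third trick, there are nine systems of dyadic squares such that every disk lies in a square of comparable size from one of them. Choose such a square $Q_j\supset D(z_j,L\rho_j)$. By the separation hypothesis, each square is chosen at most $C(L)$ times. Choose $l=l(L)$ so that the subsquares of $Q_j$ lying $l$ generations below it have diameter less than $\rho_j/100$. Call these subsquares the children of $Q_j$, and likewise for every square. The squares then form $9l$ hierarchies.

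Call a square \emph{crowded} if more than $s$ points of $Z$ remain in it after any one child is removed. Put $m(Q)=\min(\#(Z\cap Q),s/2)$. The sum of $m$ over the children of $Q$ is at least $m(Q)$. If $Q$ is crowded, this sum is at least $s\ge m(Q)+s/2$. The sum of $m$ over a whole generation is at most $\#Z$, so each hierarchy contains at most $2Nq/s$ crowded squares. For $s$ large, some $Q_j$ is not crowded.
\end{proof}

\subsection{Maps close to the identity}

\begin{lemma}\label{lem:small}
Let $Q$ be a compact subset of a domain $O\subset\C$, and let $\eta>0$. There is $\eps>0$ with the following property. If $F:O\to\C$ is univalent and $|F-\id|\le2\eps$ on a continuum in $Q$ of diameter at least $1/8$, then $|F-\id|\le\eta$ on $Q$.
\end{lemma}

\begin{proof}
For small $\eps$, these maps form a locally bounded family by Koebe's theorem. Any limit as $\eps\to0$ fixes a continuum pointwise, so it is the identity.
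\end{proof}

\section{Dynamics at one level}

\subsection{Setting up}

Let $\Delta$ be a relatively compact domain on which $f$ is conformally conjugate to an irrational rotation of the unit disk. Maximality will not be needed. The domain $\Delta$ is not dense in the sphere. Otherwise $f$ would be rational; in degree one $\Delta$ is a round disk, and in higher degree $f^{-1}(\Delta)$ has another component.

After a M\"obius conjugacy and a restriction of $U$, we may therefore assume that $\ov\Delta\subset U\subset\C$, that $f(U)\subset\C$, and that the center is $0$. Let $\psi:D(0,1)\to\Delta$ be a linearizing map, and put $K_r=\psi(\ov{D(0,r)})$ for $r<1$. For $z\in\Delta$ and $j\in\Z$, write $z_j=(f|_\Delta)^j(z)$.

Let $V\subset\ov\Delta$ be the finite set of images of the critical points lying in $\ov\Delta$. By compactness there is $\sigma>0$ with two properties, for every $z\in\ov\Delta$. First, $D(z,\sigma)\subset U$. Second, $z$ lies in a Jordan domain that $f$ maps onto a Jordan domain containing $D(f(z),\sigma)$, either conformally or like a power map with critical value in $V$. We will use the following consequence.

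\begin{itemize}
\item[$(\star)$] Let $O\subset D(f(z),\sigma)$ be a simply connected domain. Suppose that a branch of $f^{-1}$ sending $f(z)$ to $z$ exists on a subdomain of $O$ that contains $O\cap V$. Then this branch extends to $O$.
\end{itemize}
Indeed, in the case of a power map, the critical value cannot lie in the subdomain, so it is not in $O$.

\subsection{Good points}

Fix a large absolute constant $M$; the estimates below show how large it must be. An index $n$ will be called a \emph{level}. Levels are always assumed to be large in terms of $M$. When the level is fixed, we write
\[
q=q_n,\qquad k=q_{n-1},\qquad X=f^k-\id,\qquad \rho=|X|,\qquad u=\frac{f^q-\id}{f^k-\id}.
\]
When it varies, we write $\rho_n$ and $u_n$. The function $u$ is holomorphic on $\Delta$.

\begin{definition}
A point $z\in\Delta\setminus\{0\}$ is \emph{good} at level $n$ if
\begin{enumerate}
\item[(i)] $|z_j-z|\ge\rho(z)/2$ for $0<|j|<q$;
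\item[(ii)] $f^q$ is defined and injective on $B(z)=D(z,M\rho(z))$;
\item[(iii)] $|f^q-\id|\le\rho(z)/M$ on $B(z)$.
\end{enumerate}
\end{definition}

In the rest of this section, we assume that all nonzero points of $K_r$ are good. Let $\mathcal N$ be the union of the disks $D(z,100\rho(z))$ for $z\in K_r\setminus\{0\}$.

\begin{lemma}\label{lem:local}
Let $x\in\mathcal N$ and $x'=x+\tau X(x)$, with $\tau\in\C$ and $|\tau|\le500$. Then $X(x)\neq0$, and for $0\le j\le q$,
\begin{align}
X(x')&=\big(1+O(M^{-1/3})\big)X(x),\label{eq:X}\\
f^j(x')&=f^j(x)+\big(\tau+O(M^{-1/3})\big)X(f^j(x)),\label{eq:affine}\\
|f^q(x')-x'|&\le2\rho(x)/M.\label{eq:G}
\end{align}
Moreover, $f^j$ is injective on $\mathcal N\cup\{0\}$.
\end{lemma}

\begin{proof}
Let $z\in K_r\setminus\{0\}$ and $\rho=\rho(z)$. By (ii) and Koebe's theorem, for $|w-z|\le M\rho/2$,
\[
f^j(w)=z_j+(f^j)'(z)(w-z)\Big(1+O\Big(\frac{|w-z|}{M\rho}\Big)\Big).
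\]
Taking $w=z_k$ gives
\begin{equation}\label{eq:der}
X(z_j)=\big(1+O(1/M)\big)(f^j)'(z)X(z).
\end{equation}
By (i) at $z_k$, we have $\rho(z_k)\le2\rho$. So $\lambda=(f^k)'(z)$ satisfies $|\lambda|\le3$, and
\[
X(w)=X(z)+(\lambda-1)(w-z)+O\big(|w-z|^2/(M\rho)\big).
\]

We claim that $|\lambda-1|<M^{-1/3}$. Otherwise, by Rouch\'e's theorem, $X$ has exactly one zero $p$ in $D(z,4M^{1/3}\rho)$, and $p\in D(z,2M^{1/3}\rho)$. The point $f^q(p)$ is also a zero of $X$, so (iii) forces $f^q(p)=p$. As $k$ and $q$ are coprime, $f(p)=p$. By (iii), $|f'(p)|^q\in[1/2,2]$. Hence $|(f^j)'|$ is bounded above and below on this disk for all $j\le q$. Then $z_0,\dots,z_{q-1}$ lie in $D(p,CM^{1/3}\rho)$, and they are $c\rho$-separated by (i) and \eqref{eq:der}. This is impossible for large $n$.

The claim gives \eqref{eq:X} and $X(x)\ne0$, and then \eqref{eq:G} follows from (iii). Koebe's theorem gives \eqref{eq:affine}, because $f^j(x+X(x))=f^j(x)+X(f^j(x))$.

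Finally, if two points of $\mathcal N$ have the same image under $f^q$, then by (iii) they lie in a common disk $B(z)$, so they are equal. No point of $\mathcal N$ is mapped to $0$, by \eqref{eq:G} and \eqref{eq:X}, since $X(0)=0$. Thus $f^q$, and with it every $f^j$, is injective on $\mathcal N\cup\{0\}$.
\end{proof}

\subsection{Polygons}

Call $w$ \emph{admissible} if $w\in D(z,60\rho(z))$ for some $z\in K_r\setminus\{0\}$. The admissible points form a connected open set. For such a $w$, put $w_i=f^i(w)$ for $0\le i<q$, and read these indices modulo $q$. Let $P(w)$ be the oriented closed polygon with edges $[w_i,w_{i+k}]$. It passes through all the $w_i$, since $k$ and $q$ are coprime.

By Lemma~\ref{lem:local}, $P(w)\subset\mathcal N$, and for $0\le j\le q$ and $|\tau|\le100$,
\begin{equation}\label{eq:shift}
f^j\big(w_i+\tau X(w_i)\big)=w_{i+j}+\big(\tau+O(M^{-1/3})\big)X(w_{i+j}).
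\end{equation}
Also, the edge starting at $w_i$ is the vector $(1+O(M^{-1/3}))X(w_i)$.

\begin{lemma}\label{lem:polygon}
For every admissible $w$, the polygon $P(w)$ is a Jordan curve surrounding $0$. Its closed interior lies in $\mathcal N\cup\{0\}$. Its part in $D(w_i,100\rho(w_i))$ is contained in a single subarc, all of whose edges are of the form $(1+O(M^{-1/3}))X(w_i)$.
\end{lemma}

\begin{proof}
Consider an edge meeting $D(w_i,200\rho(w_i))$, and let $a$ be its initial vertex. Then $|a-w_i|\le202\max(\rho(a),\rho(w_i))$. By \eqref{eq:X}, this edge is the vector $(1+O(M^{-1/3}))X(w_i)$. So every strand of $P(w)$ that meets $D(w_i,100\rho(w_i))$ is almost straight, and crosses the diameter of $D(w_i,200\rho(w_i))$ perpendicular to $X(w_i)$. All crossings of this diameter are in the same direction.

If $P(w)$ is simple, then consecutive crossings of a segment have opposite directions, so there is only one strand. This proves the last assertion for simple polygons. It also shows that a limit of simple polygons $P(w)$ is simple. Hence the set of admissible $w$ with $P(w)$ simple is both open and closed.

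For $w$ near $0$, the polygon is close, after rescaling, to the one with vertices $e^{2\pi ij\theta}$, $0\le j<q$. The latter is convex, because circularly consecutive vertices have indices differing by $\pm k$ modulo $q$. So all the polygons are simple. They surround $0$, since $0\notin\mathcal N$.

If $x\ne0$ lies inside $P(w)$, move $w$ towards $0$ through admissible points. The winding number about $x$ changes, so $x$ lies on one of these polygons. Thus $x\in\mathcal N$.
\end{proof}

By continuity, the interior lies on the same side of all these oriented polygons. For $z\in K_r\setminus\{0\}$, put $z^+=z\pm50\,iX(z)$, choosing the sign that points to the exterior of $P(z)$. By \eqref{eq:affine} and Lemma~\ref{lem:polygon},
\begin{equation}\label{eq:push}
\text{the interior of $P(z^+)$ contains the disks }D(z_j,40\rho(z_j)),\quad 0\le j<q.
\end{equation}

\section{Reduction of the Main Theorem}

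The proof has three steps, which are carried out in Sections~\ref{s:good}, \ref{s:domain} and~\ref{s:compare}. The first shows that points remain good as long as $u$ and $\rho$ are small.

\begin{proposition}\label{prop:good}
There are $\eps\in(0,1/M)$ and $\rho_*>0$, depending on $f$, with the following property at every large level with $\alpha_n\le\eps/4$. If $|u|\le\eps$ and $\rho\le\rho_*$ on $K_r$, then all nonzero points of $K_r$ are good.
\end{proposition}

Call the level $n$ \emph{high} if $\alpha_n\le\eps/4$. For a high level, let
\[
r_n=\sup\{r<1:\ |u_n|<\eps\text{ and }\rho_n<\rho_*\text{ on }K_r\}.
\]
We say that the level is \emph{free} if $r_n=1$, and \emph{blocked} otherwise.

\begin{lemma}\label{lem:fade}
As $n\to\infty$ through high levels, $r_n\to1$, and the supremum of $\rho_n$ on $\psi(D(0,r_n))$ tends to $0$.
\end{lemma}

\begin{proof}
On a fixed $K_r$, we have $\rho_n\to0$ and $|u_n|/\alpha_n\to1$ uniformly. So $r_n\to1$.

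If the second claim fails, there are levels $n$, and points $z^{(n)}$ good at level $n$, such that $z^{(n)}$ converges and $\rho_n(z^{(n)})$ has a positive limit. Take two such levels $n<m$, both large. Then $z^{(m)}$ lies in the disk $B(z^{(n)})$ of level $n$. By (iii), $f^{q_n}$ moves $z^{(m)}$ by less than $\rho_m(z^{(m)})/2$. This contradicts (i) at level $m$.
\end{proof}

At a large blocked level, there is therefore a point $z_n^*\in\partial K_{r_n}$ with $|u_n(z_n^*)|=\eps$. The second step builds a domain around it.

\begin{proposition}\label{prop:domain}
For every large blocked level $n$ there is a Jordan domain $D_n\ni0$ with the properties below. Here $y_n=g_{D_n}/2\pi$, with pole $0$, and $\phi_n$ is a $1$-periodic universal covering from the upper half-plane to $D_n\setminus\{0\}$, so that $y_n(\phi_n(w))=\Im w$.
\begin{enumerate}
\item The function $u_n$ is holomorphic on $D_n$, with $|u_n|\le1$, and $y_n(z_n^*)\ge c\beta_{n-1}$.
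\item For $0\le j\le q_n$, the map $f^j$ sends $\{y_n\ge\beta_{n-1}/10\}$ into $D_n$. It lifts under $\phi_n$ to $\Phi_j(w)=w+j\theta+E_j(w)$, where
\[
|\Im E_j|\le\frac{\beta_{n-1}}{100},\qquad |E_{q_n}|\le\frac{\beta_{n-1}}{100},\qquad |E_j|\le\frac{\|j\theta\|}{10}\quad(0<j<q_n).
\]
\item Each compact subset of $\Delta$ lies in $D_n$ for all large blocked $n$.
\end{enumerate}
\end{proposition}

The third step compares two of these domains.

\begin{proposition}\label{prop:compare}
There are $c_1\in(0,1)$ and $C_1>1$, depending only on $\eps$, with the following property. Let $n<m$ be large blocked levels, and let $C_1\beta_n\le Y\le\beta_{n-1}$. Then, on the set $\{y_m\ge Y\}$,
\[
|u_n|<\eps\qquad\text{and}\qquad y_n\ \ge\ y_m-Y+c_1\beta_{n-1}\log(Y/\beta_n).
\]
\end{proposition}

\begin{proof}[Proof of the Main Theorem, assuming the three propositions]
Let $\theta\notin\HH$. We first show that \emph{there are infinitely many free levels}.

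Suppose not. Put $b=c_1/4$ and $A=\max(4/\eps,\,C_1,\,e^{2/b})$. Let $\Lambda$ be the set of levels $n\ge n_0$ with $\alpha_n\le1/A$, where $n_0$ is such a level and is large. By Lemma~\ref{lem:arith}, $\Lambda$ is infinite, and by assumption all its levels are blocked. Take $x_n$ and $\xi_n$ from that lemma. We choose $n_0$ so large that, for all $n\ge n_0$,
\[
x_n\ge A,\qquad v_n:=b(x_{n+1}-4\log A)\ge\max\big(C_1,\sqrt{x_{n+1}}\big).
\]
Let $z=z_{n_0}^*$. This point lies in $\Delta$, so by Proposition~\ref{prop:domain}(3) the numbers $y_m(z)$ are bounded below for large $m\in\Lambda$. As $\xi_m\to0$, we have
\begin{equation}\label{eq:induction}
y_m(z)\ge b\,\xi_m
\end{equation}
for all large $m\in\Lambda$.

Let $n<m$ be consecutive elements of $\Lambda$, and assume \eqref{eq:induction} for $m$. For $n<l<m$, we have $\log(1/\alpha_l)<\log A\le x_l$. So \eqref{eq:xi} gives $\xi_m\ge\xi_{n+1}-4\beta_n\log A$, and hence
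\begin{equation}\label{eq:deep}
y_m(z)\ge\beta_nv_n .
\end{equation}
Apply Proposition~\ref{prop:compare} with $Y=\beta_n\min(v_n,1/\alpha_n)$. Put $\mu=\min(x_{n+1},1/\alpha_n)$, so that $\mu\ge A$ and $Y/\beta_n\ge\sqrt\mu$. Using $4\log A\le A$, $b\log\mu\ge2$ and \eqref{eq:inverse}, we get
\[
\frac{y_n(z)}{\beta_{n-1}}\ \ge\ \alpha_nv_n-1+\frac{c_1}2\log\mu\ \ge\ b\alpha_nx_{n+1}-2+2b\log\mu\ \ge\ bx_n .
\]
This is \eqref{eq:induction} for $n$.

By descending induction, \eqref{eq:deep} holds for $n=n_0$. Proposition~\ref{prop:compare} then gives $|u_{n_0}(z)|<\eps$, contrary to the choice of $z$.

So there are infinitely many free levels. At such a level, every nonzero point of $\Delta$ is good. By (iii) and Cauchy's estimate, $|(f^{q_n})'-1|\le M^{-2}$ on $\Delta$, hence on $\ov\Delta$. Thus $f$ has no critical point in $\ov\Delta$. By (iii) and Lemma~\ref{lem:fade}, $f^{q_n}\to\id$ uniformly on $\ov\Delta$ along the free levels. So $f$ is injective on $\ov\Delta$. A holomorphic map that is injective on a compact set, and has no critical point there, is injective on a neighborhood of it.
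\end{proof}

\section{Proof of Proposition~\ref{prop:good}}\label{s:good}

Near $0$ the iterates are almost linear. Since $\alpha_n\le1/(4M)$ and $n$ is large, all nonzero points close enough to $0$ are good. Goodness also passes to limits in $\Delta\setminus\{0\}$. By a continuity argument in $r$, it is enough to prove the following.

\smallskip
\emph{Assume that $|u|\le\eps$ and $\rho\le\rho_*$ on $K_r$, and that all nonzero points of $K_r$ are good. Then each such point $z$ satisfies} (i) \emph{with $3/4$ in place of $1/2$, and} (ii), (iii) \emph{with $2M$ in place of $M$.}
\smallskip

For $0<j<q$, the point $z_j$ is a vertex of $P(z)$, so Lemma~\ref{lem:polygon} gives $|z_j-z|\ge0.9\rho(z)$. In the same way, $|z-z_{-j}|\ge0.9\rho(z_{-j})$. If this distance is less than $\rho(z)$, then $\rho(z_{-j})\ge0.9\rho(z)$ by \eqref{eq:X}. This improves (i).

We will improve (ii) at one well-chosen point of the orbit, and then transport the result to $z$.

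\subsection{Choice of a point in the orbit}

Apply Lemma~\ref{lem:count} to $z_0,\dots,z_{q-1}$, with radii $\rho(z_j)$, with $L=40M$, and with
\[
Z=\{z_l:\ |l|<2q\}\cup\{f^i(v):\ v\in V,\ 0\le i<q\}.
\]
We obtain an index $j$ and a number $s$ that depends only on $M$ and $\#V$. Near $z_j$, use the affine coordinate in which $z_j=0$ and $\rho(z_j)=1$. Let $O^0=D(0,1/4)$ in this coordinate.

The set $Z\cap D(0,L)$ is covered by $s$ points and a disk of radius $1/100$. So we can choose a circle $\Gamma$ centered at $0$, of radius between $L/2$ and $3L/4$, and a radius of that circle, both at distance at least $\delta$ from $Z\setminus O^0$. Here $\delta>0$ is small and depends only on $s$ and $L$. The radius of $\Gamma$ can be taken from a fixed finite set.

Let $\gamma^+$ and $\gamma^-$ be the two paths made of the chosen radius followed by one half of $\Gamma$. Let $O^\pm$ be the union of $O^0$ with the $\delta$-neighborhood of $\gamma^\pm$. These domains are simply connected, and up to rotation they have finitely many possible shapes. They meet $Z$ only inside $O^0$. By (i), they contain no point $z_{j+l}$ with $0<|l|<q$.

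\subsection{Pulling back}

For $0\le i\le q$, the point $z_{j-i}$ is good. By \eqref{eq:affine}, there is a branch $h_i$ of $f^{-i}$ on $O^0$, with
\[
h_i(z_j)=z_{j-i}\qquad\text{and}\qquad h_i(O^0)\subset D(z_{j-i},\rho(z_{j-i})).
\]
We assume that $(L+1)\rho_*<\sigma$.

Let $O_0$ be $O^+$ or $O^-$. We define simply connected domains $O_i\supset h_i(O^0)$, which $f^i$ maps injectively into $O_0$. Given $O_i$ with $i<q$, let $O_i'$ be the component of $O_i\cap D(z_{j-i},\sigma)$ containing $z_{j-i}$. It contains $h_i(O^0)$.

If $v\in V\cap O_i'$, then $f^i(v)\in Z\cap O_0\subset O^0$. So $v\in h_i(O^0)$, by injectivity. By $(\star)$, the branch $h_{i+1}\circ f^i$ of $f^{-1}$ extends from $h_i(O^0)$ to $O_i'$. Let $O_{i+1}$ be the image of $O_i'$ under this branch.

We now bound the total loss caused by the cuts. Let $g_i$ be the Green function of $O_i$ with pole $z_{j-i}$. The domain $O_i$ contains no point $z_{j-i+l}$ with $0<|l|<q$, since $f^i$ would send it to $z_{j+l}\in O_0$. This has two consequences. First, Lemma~\ref{lem:cusp} applies to $O_0,\dots,O_{q-1}$. Second, taking $l=k$ gives $\rad O_i\le4\rho_*$, so Koebe's theorem gives $g_i\le C\sqrt{\rho_*/\sigma}$ outside $D(z_{j-i},\sigma/2)$.

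By Lemmas~\ref{lem:cut} and~\ref{lem:cusp},
\[
\log\frac{\rad O_0}{\rad f^q(O_q)}=\sum_{i<q}\log\frac{\rad O_i}{\rad O_i'}\le\frac{C}{\sigma^2}\,\mathcal A\,\sqrt{\rho_*/\sigma},
\]
where $\mathcal A$ is the area of the $\sigma$-neighborhood of $\ov\Delta$. The right side is as small as we wish if $\rho_*$ is small, independently of $n$.

A simply connected subdomain of $O_0$ with almost the same conformal radius contains any prescribed compact subset of $O_0$. So, for a suitable $\rho_*$, the domain $f^q(O_q)$ contains the union of $D(0,1/5)$ and the $\delta/2$-neighborhood of $\gamma^\pm$. We have thus extended $h_q$ to a univalent map $h_q^\pm$ on this union.

\subsection{Closing the loop}

The component of $K_r\cap\ov{D(0,1/8)}$ containing $z_j$ has diameter at least $1/8$. For $w$ in it, $h_q(w)=w_{-q}$. By Lemma~\ref{lem:local},
\[
|w_{-q}-w|=|u(w_{-q})|\,\rho(w_{-q})\le2\eps .
\]
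If $\eps$ is small in terms of $s$ and $M$, Lemma~\ref{lem:small} gives $|h_q^\pm-\id|\le\delta/100$ on the $\delta/4$-neighborhood of $\gamma^\pm$.

At the common endpoint of $\gamma^+$ and $\gamma^-$, the value of $h_q^-$ therefore lies in the image of $h_q^+$, on which $f^q$ is injective. So the two branches agree there. Hence $h_q$ is single-valued near $\Gamma$, and so is $h_i=f^{q-i}\circ h_q$.

The Jordan curves $\Gamma_i=h_i(\Gamma)$ lie in disks of radius $\sigma$ on which $f$ is holomorphic. Also, $f$ maps $\Gamma_{i+1}$ homeomorphically onto $\Gamma_i$. By the argument principle, it maps the interior of $\Gamma_{i+1}$ conformally onto the interior of $\Gamma_i$. So all the $h_i$ extend univalently to the interior of $\Gamma$. Continuation along the chosen radius shows that these extensions agree with the original branches.

\subsection{Back to the point $z$}

The interior of $\Gamma_q$ contains $D^*=D(0,L/2-1)$. So $f^q$ is defined and injective on $D^*$, and therefore on $h_j(D^*)$. By Koebe's one-quarter theorem and \eqref{eq:der}, $h_j(D^*)$ contains $D(z,4M\rho(z))$. This improves (ii).

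On the component of $K_r\cap\ov{D(z,\rho(z)/8)}$ containing $z$, we have $|f^q-\id|=|u|\rho\le2\eps\rho(z)$. For $\eps$ small, Lemma~\ref{lem:small} gives $|f^q-\id|\le\rho(z)/(2M)$ on $D(z,2M\rho(z))$. This improves (iii). \qed

\section{Proof of Proposition~\ref{prop:domain}}\label{s:domain}

We apply Section~3 with $r=r_n$. Write $z^*=z_n^*$, and let $D=D_n$ be the interior of $P((z^*)^+)$. We drop the index $n$ from $y$ and $\phi$. By Lemma~\ref{lem:polygon} and \eqref{eq:G}, $u$ is holomorphic on $D$, with $|u|\le2/M$. For $0\le j\le q$, the map $f^j$ is injective on $\ov D$.

The curve $\partial D$ lies within $100\sup\rho$ of $\partial K_{r_n}$ and surrounds $0$. So part (3) follows from Lemma~\ref{lem:fade}.

\subsection{The Green function is almost invariant}

Put $\kappa=M^{-1/4}$, and define a collar and its height by
\[
\mathcal C=\{x\in\ov D:\ \dist(x,\partial D)\le\kappa\rho(x)\},\qquad\eta=\max_{\mathcal C}y .
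\]
Let $0\le j\le q$. By \eqref{eq:shift} and injectivity, if $x$ and $f^j(x)$ lie in $\ov D$ and one of them is on $\partial D$, then both are in $\mathcal C$.

Let $D'$ be the component of $D\cap f^{-j}(D)$ containing $0$. The boundaries of $D'$ and $f^j(D')$ lie in $\mathcal C$, so both domains contain $\{y>\eta\}$. The function $y\circ f^j-y$ is harmonic on $D'$, including at $0$. The maximum principle now gives
\begin{equation}\label{eq:inv}
|y\circ f^j-y|\le\eta\quad\text{on }D .
\end{equation}
(Outside $D'$, both terms lie in $[0,\eta]$.)

To bound $\eta$, take $x\in\mathcal C$ with $y(x)=\eta$. By Beurling's estimate, there is $x'$ with
\[
|x'-x|\le\rho(x)/10\qquad\text{and}\qquad y(x')\ge c\kappa^{-1/2}\eta\ge2\eta .
\]
By \eqref{eq:inv}, the $q$ points $f^j(x')$, $0\le j<q$, lie in $\{y\ge y(x')/2\}$. By \eqref{eq:shift} and Lemma~\ref{lem:polygon}, each of them is within $\rho/5$ of $\partial D$ and at distance at least $\rho/2$ from the others, where $\rho$ is evaluated at that point. So their mutual hyperbolic distances in $D$ are at least $c$.

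The set $\{y\ge t\}$ contains at most $C(1+1/t)$ points with such a separation. Hence $y(x')\le C/q$, and
\[
\eta\le\eta_0:=C\sqrt\kappa/q .
\]
By choosing $M$ large, we can make $\eta_0/\beta_{n-1}$ as small as we wish.

By \eqref{eq:push}, the polygon $P(z^*)$ has hyperbolic length at most $q$ in $D$, and each of its edges has length at most $1$. It surrounds $0$, so one of its vertices satisfies $y\ge c/q$. By \eqref{eq:inv}, $y(z^*)\ge c/q-\eta_0$. This completes part (1).

\subsection{The iterates are almost rotations}

On $\{\Im w>\eta_0\}$, lift $f^j$ to $\Phi_j(w)=w+j\theta+E_j(w)$, with $E_j$ holomorphic, $1$-periodic and tending to $0$ at $i\infty$. By \eqref{eq:inv}, $|\Im E_j|\le\eta_0$. Hence
\begin{equation}\label{eq:grad}
|E_j'(w)|\le C\eta_0/\Im w\qquad\text{for }\Im w\ge2\eta_0 .
\end{equation}

A point $x$ with $y(x)=2\eta_0$ is outside $\mathcal C$. By \eqref{eq:G}, $|f^q(x)-x|\le2M^{-3/4}\dist(x,\partial D)$. So, on the line $\Im w=2\eta_0$, the function $\Phi_q(w)-w$ is within $\eta_0$ of a fixed integer. By the maximum principle, this remains true above the line and at $i\infty$. Therefore $|E_q|\le2\eta_0$ for $\Im w\ge2\eta_0$.

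Now let $0<j<q$ and $\Im w\ge T\eta_0$, where $T$ is a large absolute constant. For $0\le l<q$, the lift of $f^{j+l}$ can be computed in two orders:
\[
E_{j+l}(w)=E_l(w)+E_j(\Phi_l(w))=E_j(w)+E_l(\Phi_j(w)).
\]
Summing the first identity over $l$ gives
\[
\sum_{l<q}E_j(\Phi_l(w))=\sum_{l<j}\big(E_{q+l}(w)-E_l(w)\big)=\sum_{l<j}E_q(\Phi_l(w)).
\]
So the average of $E_j(\Phi_l(w))$ over $l$ has modulus at most $2\eta_0$. The second identity, periodicity and \eqref{eq:grad} give
\[
|E_j(\Phi_l(w))-E_j(w)|=|E_l(\Phi_j(w))-E_l(w)|\le\frac CT\big(\|j\theta\|+|E_j(w)|\big).
\]
Therefore
\[
|E_j(w)|\le2\eta_0+\frac CT\big(\|j\theta\|+|E_j(w)|\big).
\]
Choose $T$ with $C/T\le1/100$, and then $M$ so large that $T\eta_0\le\beta_{n-1}/100$. As $\|j\theta\|\ge\beta_{n-1}$, part (2) follows. \qed

\section{Proof of Proposition~\ref{prop:compare}}\label{s:compare}

\subsection{The function $u_n$ is small deep inside $D_m$}

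Let $x=\phi_m(w)$, with $\Im w\ge Y/2$. We may assume that $C_1\ge10$, so $Y\ge10\beta_n\ge10\beta_{m-1}$. Apply Proposition~\ref{prop:domain}(2) at level $m$. Modulo $1$, the lift of $f^{q_n}$ moves $w$ by at most $1.1\beta_n$. The lift of $f^{q_{n-1}}$ moves it by at least $0.9\beta_{n-1}\ge0.9Y$.

The map $\phi_m$ is univalent on $D(w,Y/2)$. So Koebe's theorems give
\[
|f^{q_n}(x)-x|\le C\beta_n|\phi_m'(w)|,\qquad|f^{q_{n-1}}(x)-x|\ge cY|\phi_m'(w)| .
\]
Hence
\begin{equation}\label{eq:usmall}
|u_n|\le C\beta_n/Y\quad\text{on }\{y_m\ge Y/2\}.
\end{equation}
For $C_1$ large, this is less than both $\eps$ and $(\beta_n/Y)^{1/2}$. The first assertion follows.

\subsection{The deep part of $D_m$ lies deep inside $D_n$}

Put $t=c_1\beta_{n-1}\log(Y/\beta_n)$. We will choose $c_1$ small, and then $C_1\ge e^{1/c_1}$, so that $t\ge\beta_{n-1}$. We claim that
\begin{equation}\label{eq:incl}
\{y_m\ge Y\}\subset\{y_n>t\}.
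\end{equation}

Suppose not. Then there is a path $\gamma$ in $\{y_m\ge Y\}\cap\{y_n\ge t\}$ from $0$ to a point $\phi_n(w)$ with $\Im w=t$. Let $\mathcal E$ be the union of the paths $f^j(\gamma)$, for $0\le j<q_n$. By Proposition~\ref{prop:domain}(2) at both levels, $\mathcal E\subset D_n\cap\{y_m\ge Y/2\}$. So \eqref{eq:usmall} holds on $\mathcal E$.

In the coordinate $\phi_n$, these paths run from $i\infty$ to the points $\Phi_j(w)$, whose heights are within $\beta_{n-1}/100$ of $t$. Increase $j$ by $q_{n-1}$ modulo $q_n$. By Proposition~\ref{prop:domain}(2), and since $\beta_n\le\beta_{n-1}/100$, the real part of $\Phi_j(w)$ then advances, modulo $1$, by an amount between $0.8\beta_{n-1}$ and $1.2\beta_{n-1}$, always in the same direction. After $q_n$ such steps we return to the starting point. So every point of the line $\Im=t$ is within $2t$ of an endpoint, modulo $1$.

Let $\omega$ be the harmonic measure of $\mathcal E$ in $D_n\setminus\mathcal E$, extended by $1$ on $\mathcal E$. By Beurling's estimate and Harnack's inequality, $\omega\ge c$ on $\{y_n=t\}$. As $\omega$ is superharmonic, $\omega\ge c\min(1,y_n/t)$ on $D_n$. Proposition~\ref{prop:domain}(1) gives $\omega(z_n^*)\ge c\beta_{n-1}/t$. Since $|u_n|\le1$ on $D_n$, the two-constants theorem yields
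\[
\eps=|u_n(z_n^*)|\le(\beta_n/Y)^{c\beta_{n-1}/(2t)}=e^{-c/(2c_1)} .
\]
This is false if $c_1$ is small in terms of $\eps$, which proves \eqref{eq:incl}.

Finally, up to the factor $2\pi$, the functions $y_m-Y$ and $y_n-t$ are the Green functions of $\{y_m>Y\}$ and $\{y_n>t\}$, with pole $0$. By \eqref{eq:incl}, $y_m-Y\le y_n-t$ on $\{y_m\ge Y\}$. \qed

\section{Proof of Theorems~\ref{thm:structure} and~\ref{thm:ring}}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Part (1) was obtained in the proof of the Main Theorem. For the other parts, fix a large free level $n$. The results of Section~3 then apply to every $K_r$.

Let $S<\infty$ be the supremum of the areas enclosed by the polygons $P(z)$, for $z\in\Delta\setminus\{0\}$. Take $z$ such that $P(z)$ encloses area at least $S/2$. By the isoperimetric and Cauchy--Schwarz inequalities, $\sum_{j<q}\rho(z_j)^2\ge cS/q$.

Suppose that $P(z^+)$ contains a point $x\in\Delta$. By \eqref{eq:shift}, $P(x)$ follows $P(z^+)$ with an error $O(M^{-1/3})\rho$. So it encloses the disks $D(z_j,30\rho(z_j))$, and hence $P(z)$. The disks $D(z_j,\rho(z_j)/4)$ are disjoint, and a definite fraction of each lies outside $P(z)$. Thus $P(x)$ encloses more area than $P(z)$, by at least $cS/q$.

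This is impossible if the area enclosed by $P(z)$ is close enough to $S$. For such a $z$, the polygon $P(z^+)$ misses $\Delta$, so its closed interior $J_n$ contains $\ov\Delta$.

By Lemma~\ref{lem:polygon}, $J_n$ lies within $100\sup_\Delta\rho_n$ of $\Delta$, and this distance tends to $0$ along the free levels. Any two points outside $\ov\Delta$ therefore lie in the connected set $\widehat\C\setminus J_n$ for some $n$. So $\widehat\C\setminus\ov\Delta$ is connected, which is part (2).

By Lemmas~\ref{lem:local} and~\ref{lem:polygon}, $\rho_n>0$ on $J_n\setminus\{0\}$. Passing to the limit in (i), we get $|f^j(p)-p|\ge\rho_n(p)/2>0$ for $p\in\partial\Delta$ and $0<j<q_n$. As $n$ can be arbitrarily large, part (3) follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ring}]
Cut the sphere along an invariant analytic curve in the annulus, and keep the side containing the given boundary component. Glue a round disk along the cut, using the linearizing coordinate. The result is conformally a sphere.

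On this sphere, $f$ and the rotation of the glued disk define a holomorphic map near the closure of a rotation disk. The boundary of that disk is the given component, and its rotation number is $\pm\theta\notin\HH$. The proof of Theorem~\ref{thm:main} did not use maximality, so it applies. Near the boundary component, the new map is conformally conjugate to $f$.
\end{proof}

\begin{thebibliography}{DLZ}

\bibitem[BF]{BF} A.~M. Benini and N.~Fagella, \emph{Singular values and bounded Siegel disks}, Math. Proc. Cambridge Philos. Soc. 165 (2018); arXiv:1211.4535.

\bibitem[BS]{BS} I.~Benjamini and O.~Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. 6 (2001), no.~23.

\bibitem[BCR]{BCR} X.~Buff, A.~Ch\'eritat and P.~Roesch, \emph{Biggest bounded type Siegel disks of monic polynomials include those that stick to all critical points}, arXiv:2606.24833.

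\bibitem[Ch]{Ch} D.~Cheraghi, \emph{Topology of irrationally indifferent attractors}, Ann. Sci. \'Ec. Norm. Sup\'er. (2025).

\bibitem[C]{C} A.~Ch\'eritat, \emph{Relatively compact Siegel disks with non-locally connected boundaries}, Math. Ann. 349 (2011), 529--542.

\bibitem[CR]{CR} A.~Ch\'eritat and P.~Roesch, \emph{Herman's condition and Siegel disks of bi-critical polynomials}, Comm. Math. Phys. 344 (2016); arXiv:1111.4629.

\bibitem[DLZ]{DLZ} D.~Dudko, Y.~Luo and R.~Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

\bibitem[DL]{DL} D.~Dudko and M.~Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.

\bibitem[GM]{GM} J.~B. Garnett and D.~E. Marshall, \emph{Harmonic Measure}, Cambridge University Press, 2005.

\bibitem[G]{G} \'E.~Ghys, \emph{Transformations holomorphes au voisinage d'une courbe de Jordan}, C. R. Acad. Sci. Paris 298 (1984), 385--388.

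\bibitem[GS]{GS} J.~Graczyk and G.~\'Swi\c{a}tek, \emph{Siegel disks with critical points in their boundaries}, Duke Math. J. 119 (2003), 189--196.

\bibitem[H]{H} M.~R. Herman, \emph{Are there critical points on the boundaries of singular domains?}, Comm. Math. Phys. 99 (1985), 593--612.

\bibitem[PM]{PM} R.~P\'erez-Marco, \emph{Solution to Briot and Bouquet problem on singularities of differential equations}, arXiv:1802.03630.

\bibitem[SY]{SY} M.~Shishikura and F.~Yang, \emph{The high type quadratic Siegel disks are Jordan domains}, arXiv:1608.04106.

\bibitem[Y]{Y} J.-C. Yoccoz, \emph{Analytic linearization of circle diffeomorphisms}, in: Dynamical Systems and Small Divisors (Cetraro, 1998), Lecture Notes in Math. 1784, Springer, 2002, 125--173.

\end{thebibliography}

\end{document}
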